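\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Md}{\mathcal M^\delta}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sharp exponents in spaces of nonconstant curvature]
{Sharp exponents for Nikodym maximal functions and oscillatory integrals in spaces of nonconstant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1997 Minicozzi and Sogge \cite{MS} showed that two central conjectures of Euclidean harmonic analysis do not survive the passage to curved space. The first concerns the Nikodym maximal function. On a connected Riemannian manifold $M^n$, $n\ge3$, let $\Md f(x)$ be the supremum of the averages of $|f|$ over the $\delta$-neighborhoods of all geodesics through $x$ of a fixed small length $r$. C\'ordoba's conjecture \cite{Co} was that in Euclidean space
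\begin{equation}\label{nik}
\|\Md f\|_{L^q(K)}\le C_\e\,\delta^{1-n/p-\e}\|f\|_{L^p},\qquad q=(n-1)p',\quad \e>0,
\end{equation}
for all $1\le p\le n$. Here $K$ is a compact set. It was proved in \cite{MS} that \eqref{nik} is true on every manifold for $p\le(n+1)/2$, and that in odd dimensions nothing more is true in general. The worst examples there have very degenerate curvature, and the question was raised of what happens in better behaved spaces, such as those whose curvature is pinched away from zero.

The case of constant curvature is now understood. Sogge \cite{S} and Xi \cite{X} extended Wolff's Euclidean bounds \cite{W} to this setting, and Gao, Liu and Xi \cite{GLX} reduced it to the Euclidean one. Following the solution of the Kakeya set problem in $\R^3$ by Wang and Zahl \cite{WZ}, a recent manuscript of OpenAI \cite{OAI} (see also \cite{XW}) proves the local smoothing conjecture, and with it C\'ordoba's conjecture, in all dimensions. Much less is known for variable curvature. There are results in three dimensions \cite{S}, \cite{DGGZ}, \cite{DGG}, and Sogge, Xi and Xu \cite{SXX} showed that the favorable bounds are unstable under perturbation.

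In this paper we shall find the best range in which \eqref{nik} can hold if the curvature is not constant. We shall show that \emph{every} such manifold is a counterexample to \eqref{nik} for
\[
p>(2n+1)/3,
\]
and that this threshold is attained in every dimension $n\ge4$. In particular, on complex projective space and on complex hyperbolic space, \eqref{nik} holds if and only if $p\le(2n+1)/3$. Thus the critical exponent of a manifold never lies strictly between $(2n+1)/3$ and $n$.

These facts are the case $k=1$ of a more general result. Call $M^n$ a \emph{$k$-quotient} if each of its points has a neighborhood which is the base of a Riemannian submersion whose total space has dimension $n+k$ and constant curvature. We shall prove that for $n\ge4$ the estimate \eqref{nik} holds on every $k$-quotient when
\begin{equation}\label{pk}
p\le p_k=\frac{(k+1)n+k}{2k+1}.
\end{equation}
For each $1\le k\le n-4$ we shall also write down a real analytic metric for which this is the exact range. The exponents $p_k$ descend from the Euclidean value $p_0=n$ toward the universal value $(n+1)/2$.

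The main step is an inequality which is valid on all manifolds of dimension $n\ge4$:
\begin{equation}\label{univ}
|\{x\in K:\ \Md\chi_E(x)>\sigma\}|\le C_\e\,\delta^{-\e}\sigma^{-n}\bigl(|E|+\delta^{1-n}|E|^2\bigr).
\end{equation}
The first term is the Euclidean bound. The second is smaller by a factor of $\sigma$ than the bound $\sigma^{-n-1}\delta^{1-n}|E|^2$ obtained in \cite{MS} from Bourgain's bush argument \cite{B1}, and all of our examples saturate it. The idea is that geodesics which meet at a very small angle behave like lines, so that the Euclidean theorem applies to them. If most of the angles are larger, one can run Wolff's hairbrush argument along a stem which is too short to detect the curvature. On a $k$-quotient we combine \eqref{univ} with an $L^{n+k}$ estimate obtained by lifting geodesics to lines. Lifting curves to lines in a higher dimension is a device which was used for other families of curves by Nadjimzadah \cite{N} and by He and Jian \cite{HJ}.

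The second conjecture considered in \cite{MS} goes back to H\"ormander \cite{H}. Let
\[
S_\lambda f(x)=\int e^{i\lambda\dist(x,y)}a(x,y)f(y)\,dy,
\]
where $a\in C_0^\infty$ is supported in $\{(x,y)\in K\times K:\ 0<\dist(x,y)<r\}$. The problem is to decide for which $q\ge 2n/(n-1)$ one has
\begin{equation}\label{osc}
\|S_\lambda f\|_{L^q}\le C_\e\,\lambda^{-n/q+\e}\|f\|_{L^p},\qquad q=\tfrac{n+1}{n-1}\,p',\quad\e>0 .
\end{equation}
After Bourgain's counterexamples for general phases \cite{B2}, it was shown in \cite{MS} that for odd $n$ this can fail whenever $q<2(3n+1)/3(n-1)$. For the matching positive theory see Lee \cite{L}, Guth, Hickman and Iliopoulou \cite{GHI}, and Gao, Wu and Xi \cite{GWX}. The work of Guo, Wang and Zhang \cite{GWZ} and of Dai, Gong, Guo and Zhang \cite{DGGZ} shows that, for analytic metrics, the full range forces constant curvature.

Here too we shall find the exact size of the gap. On every manifold of nonconstant curvature \eqref{osc} fails for $q<2(5n+1)/5(n-1)$, and on complex projective spaces of real dimension $n\ge8$ it holds for all other $q$. More generally, if $n\ge7$ it holds on every $k$-quotient for
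\begin{equation}\label{qk}
q\ge q_k=2+\frac{4(2k+1)}{(3k+2)(n-1)},
\end{equation}
and the same metrics as before show that this is sharp. These exponents run from $q_0=2n/(n-1)$ to the exponent of \cite{MS}. The proof feeds our geometric estimate into the method of Wang and Wu \cite{WW}, which was brought to variable coefficients in \cite{GWX}.

Our negative results are self-contained. The positive ones use the Euclidean theorems of \cite{OAI} and, for oscillatory integrals, the refined decoupling theorem. These are stated where they are needed. We do not determine the critical exponents of a general metric. We also leave open the sharp range in \eqref{osc} when $n\le6$, and on complex hyperbolic space.

Throughout, $m=n-1$. We say that \eqref{nik} or \eqref{osc} holds on $M^n$ if, for each compact $K$, it holds for all small enough $r$. The questions are therefore local, and completeness plays no role.

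\section{Negative results for the Nikodym maximal function}

We begin by putting \eqref{nik} in a convenient form. Given a set $E$ and $0<\sigma\le1$, write
\begin{equation}\label{omega}
\Omega=\{x\in K:\ \Md\chi_E(x)>\sigma\},\qquad V=|E|/(\sigma\delta^m).
\end{equation}
Since $q/p=m/(p-1)$ and $q=m+q/p$, the restricted weak-type version of \eqref{nik} reads
\begin{equation}\label{weak}
|\Omega|\le C_\e\,\delta^{-\e}(\delta/\sigma)^m\,V^{m/(p-1)} .
\end{equation}
As a loss of $\delta^{-\e}$ is allowed, the usual dyadic decomposition of $f$ and $\Md f$ shows that \eqref{weak} is equivalent to \eqref{nik}.

\medskip
\noindent{\bf Definition.} Let $k\ge1$. A \emph{focusing pair of order $k$} consists of two Jacobi fields $J_1,J_2$, normal to a unit speed geodesic $\gamma$, such that $J_1(0)=0$, $J_2(0)\ne0$, and $J_1\wedge J_2$ has a zero of order exactly $k+2$ at $t=0$.
\medskip

This is an infinitesimal form of the focusing in the three-dimensional examples of \cite{MS}, and it is related to the contact orders of \cite{DGGZ}. Only two Jacobi fields are involved, however large $n$ is. In the other $n-3$ normal directions we shall just let the geodesics converge to a point.

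\begin{prop}\label{neg1}
If $M^n$ carries a focusing pair of order $k$, then \eqref{nik} fails for $p>p_k$, however small $r$ is.
\end{prop}

\begin{proof}
Use Fermi coordinates $(t,x')\in\R\times\R^m$ about $\gamma$. By hypothesis
\begin{equation}\label{J1}
J_1(t)=c(t)J_2(t)+t^{k+2}e(t),
\end{equation}
where $c$ and $e$ are smooth, $c(0)=0$, and $e(0)$, $J_2(0)$ are linearly independent. Choose normal Jacobi fields $J_3,\dots,J_m$ which vanish at $0$ and whose derivatives there complete these two vectors to a basis. Then $|\det(J_1,\dots,J_m)|\approx|t|^{m+k}$ for small $t$.

There is a smooth family of geodesics, written as graphs $x'=\gamma_w(t)$, with
\[
\gamma_w(t)=\sum_{j=1}^m w_jJ_j(t)+O(|w|^2).
\]
Fix small $0<t_1<t_2<r/2$. Because the determinant does not vanish, the map
\begin{equation}\label{diffeo}
(t,w)\mapsto(t,\gamma_w(t))
\end{equation}
is a diffeomorphism near $[t_1,t_2]\times\{0\}$.

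For small $\rho>0$ put
\begin{equation}\label{param}
\theta=\rho^{k+2},\qquad\delta=\theta^2,\qquad u=\delta/\rho,
\end{equation}
and let $W$ be the box where $|w_1|\le\theta$, $|w_2|\le\theta\rho$ and $|w_j|\le u$ for $j\ge3$. Let $E$ be the set of $(t,x')$ such that $|t|\le C\rho$ and $x'$ is within $C\delta$ of the segment $\{sJ_2(t):|s|\le C\theta\rho\}$. Then
\begin{equation}\label{sizes}
|W|\approx\rho^{-2k-1}u^m,\qquad|E|\approx\rho^{-k-1}\cdot\rho\delta^m .
\end{equation}
If $w\in W$ and $|t|\le2\rho$, then $w_1t^{k+2}$, $|w|^2$ and $w_jJ_j(t)$, $j\ge3$, are all $O(\delta)$. So, by \eqref{J1}, for large $C$ the set $E$ contains the $\delta$-neighborhood of this part of $\gamma_w$.

It follows that $\Md\chi_E\gtrsim\rho$ on the image of $[t_1,t_2]\times W$ under \eqref{diffeo}, a set of measure $\approx|W|$. If we take $\sigma\approx\rho$ in \eqref{weak} we get
\[
\rho^{-2k-1}\le C_\e\,\delta^{-\e}\rho^{-(k+1)m/(p-1)} .
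\]
Letting $\rho\to0$ gives $p-1\le(k+1)m/(2k+1)$, which is $p\le p_k$.
\end{proof}

\begin{lemma}\label{schur}
If $n\ge3$ and the curvature of $M^n$ is not constant, then $M^n$ carries a focusing pair of order $1$.
\end{lemma}

\begin{proof}
For a unit vector $v$ let $\cR=R(\cdot,v)v$ be the Jacobi operator on $v^\perp$. Suppose that $\cR$ is always a scalar $c(v)$. Then $c(v)=c(v')$ for $v\perp v'$. As $n\ge3$, $c$ depends only on the base point, and Schur's theorem makes the curvature constant.

Hence there are $v$ and $e\perp v$ with $\cR e\wedge e\ne0$. Along the geodesic with initial velocity $v$, take $J_1(0)=J_2'(0)=0$ and $J_1'(0)=J_2(0)=e$. In a parallel frame the equation $J''=-\cR(t)J$ gives
\begin{equation}\label{taylor}
J_1-tJ_2=\tfrac13t^3\cR(0)e+\tfrac1{12}t^4\cR'(0)e+O(t^5),\qquad J_2=e+O(t^2).
\end{equation}
Therefore $J_1\wedge J_2=\frac13t^3\,\cR(0)e\wedge e+O(t^4)$.
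\end{proof}

\begin{corr}\label{gap1}
If \eqref{nik} holds on $M^n$, $n\ge3$, for some $p>(2n+1)/3$, then $M^n$ has constant curvature.
\end{corr}

\noindent{\bf Remark.} Suppose that $\cR(0)$ and $\cR'(0)$ fail to commute along some geodesic. Then some eigenvector $e$ of the first is not an eigenvector of the second, and \eqref{taylor} gives a focusing pair of order $2$. For such metrics \eqref{nik} requires $p\le(3n+2)/5$.

\section{Quotients of spaces of constant curvature}\label{examples}

The Hopf fibration $S^{n+1}\to\mathbb{CP}^{n/2}$ shows that complex projective space is a $1$-quotient. Complex hyperbolic space is the base of the corresponding fibration of anti-de Sitter space, which is Lorentzian. To include it, we shall speak of a \emph{generalized $k$-quotient} when the total space is allowed to be semi-Riemannian. In either case horizontal lifts of geodesics are geodesics (see \cite[Chapter 7]{ON}). For $n\ge4$ neither of these two spaces has constant curvature, so Lemma \ref{schur} applies to both.

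To see that the exponents $p_k$ and $q_k$ are sharp for larger $k$ we need further examples.

\begin{lemma}\label{ex}
If $1\le k\le n-4$, there is a real analytic $k$-quotient of dimension $n$ which carries a focusing pair of order $k$.
\end{lemma}

\begin{proof}
We may take $n=k+4$, since a Euclidean factor can be added. Fix a unit vector $v\in\R^{k+2}$ with distinct coordinates, and set $c_j=\prod_{i\ne j}(v_j-v_i)^{-1}$. Lagrange's interpolation formula gives
\begin{equation}\label{lagr}
\sum_jc_jv_j^{\,l}=0\quad(0\le l\le k),\qquad\sum_jc_jv_j^{\,k+1}=1 .
\end{equation}
On the set of $(x,y)\in(0,\infty)^{k+2}\times\R^2$ consider the cometric with symbol
\[
|\xi|^2+\sum_{j=1}^{k+2}x_j^{-2}(\eta_1+c_j\eta_2)^2 .
\]
It is positive definite because the $c_j$ are not all equal. The metric $\sum(dx_j^2+x_j^2d\phi_j^2)$ on $(0,\infty)^{k+2}\times\R^{k+2}$ is flat. Pulling back by the map $(x,\phi)\mapsto(x,\sum\phi_j,\sum c_j\phi_j)$ preserves the lengths of covectors, so this map is a Riemannian submersion. Its fibers have dimension $k$.

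The curve $x_j=1+tv_j$, $y=0$ is a geodesic with $\eta=0$. The Killing field $J_2=\partial/\partial y_1$ is a normal Jacobi field along it. We get another by varying the conserved momentum $\eta_1$. By Hamilton's equations this changes $x$ only to second order, and
\[
J_1(t)=\sum_j\frac{t}{1+tv_j}\Bigl(\frac\partial{\partial y_1}+c_j\frac\partial{\partial y_2}\Bigr).
\]
By \eqref{lagr}, the coefficient of $\partial/\partial y_2$ is $(-1)^{k+1}t^{k+2}+O(t^{k+3})$.
\end{proof}

\section{Bounds for maximal functions}

This section is devoted to the following theorem and its corollary.

\begin{theorem}\label{thmuniv}
The inequality \eqref{univ} holds on every Riemannian manifold of dimension $n\ge4$.
\end{theorem}

\begin{corr}\label{cormax}
If $n\ge4$, then \eqref{nik} holds for $1\le p\le p_k$ on every generalized $k$-quotient. This is the exact range for the metrics of Lemma \ref{ex}. On complex projective and complex hyperbolic spaces of real dimension $n\ge4$ the exact range is $1\le p\le(2n+1)/3$.
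\end{corr}

We shall use the Kakeya maximal theorem \cite[Corollary 9.1]{OAI} in its dual form. It says that if the $T$ are unit tubes of radius $h$ in $\R^N$ with $h$-separated directions, then
\begin{equation}\label{kak}
\int\Bigl(\sum\chi_T\Bigr)^{N/(N-1)}\le C_\e h^{-\e}\sum|T| .
\end{equation}
By Tao \cite{T}, this is equivalent to the bound $C_\e\delta^{-\e}$ for the Euclidean Nikodym maximal operator on $L^N(\R^N)$.

We first deduce the corollary from the theorem. Let $\pi$ be the submersion and $N=n+k$. By Beltrami's theorem, the total space has local coordinates in which its geodesics are straight. If $r$ is small, a geodesic of length $r$ through $\pi(\tilde x)$ lifts horizontally to a segment through $\tilde x$ of Euclidean length $\approx r$. The fiber over any point of the $\delta$-tube downstairs meets the $C\delta$-tube about this segment in a set of measure $\gtrsim\delta^k$. So $\Md f(\pi\tilde x)$ is dominated by the Euclidean Nikodym maximal function at $\tilde x$ of $f\circ\pi$, cut off to the coordinate patch. Hence, for any $n\ge2$,
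\begin{equation}\label{lift1}
\|\Md f\|_{L^{n+k}(K)}\le C_\e\delta^{-\e}\|f\|_{L^{n+k}} .
\end{equation}

Now use the notation \eqref{omega}. If $\Omega\ne\emptyset$ then $V\gtrsim1$, and \eqref{lift1} and \eqref{univ} together give
\[
|\Omega|\lesssim\delta^{-\e}\sigma^{-n}|E|\min\{\sigma^{-k},\,1+\sigma V\}
\lesssim\delta^{-\e}(\delta/\sigma)^m\,V\cdot V^{k/(k+1)} .
\]
This is \eqref{weak} for $p=p_k$. Smaller exponents follow by interpolation with the trivial case $p=1$. The assertions about exactness follow from Proposition \ref{neg1} and Lemma \ref{schur}. This proves the corollary.

\medskip
The theorem rests on a lemma about curves which are within $\rho$ of being straight. Let $A\ge1$, $0<h<1/2$ and $0<\rho\le1/A$. Let $\Gamma$ be a finite family of $C^2$ maps $\gamma:[0,1]\to\R^m$ with $|\gamma'|\le A$. Assume that the difference $w$ of any two distinct members satisfies, for all $t,t'\in[0,1]$,
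\begin{align}
|w''(t')|&\le A\rho\,(|w(t)|+|w'(t)|),\label{flat}\\
\rho|w(t)|+|w'(t)|&\ge h/A .\label{sep}
\end{align}
To each $\gamma$ we attach the tube $T=\{(t,x'):0\le t\le1,\ |x'-\gamma(t)|\le h\}$.

\begin{lemma}\label{core}
Let $E\subset\R^n$ and $0<s\le1$. Suppose that for each of these tubes there are two intervals of $t$, at distance at least $s$ from each other, over each of which $T\cap E$ has measure at least $\beta h^m$. Put $X=\#\Gamma$ and $V=|E|/(\beta h^m)$. Then
\begin{equation}\label{bush}
V^2\gtrsim s^mX .
\end{equation}
Moreover, at least one of the inequalities
\begin{equation}\label{alt}
V\gtrsim h^\e\beta^mX,\qquad\qquad V^2\gtrsim h^\e s^{2m+1}\beta^2X/\rho
\end{equation}
holds. The constants depend only on $n$, $A$ and $\e>0$.
\end{lemma}

\begin{proof}
By \eqref{flat} and Taylor's formula, the values of $|w|+|w'|$ at any two times are comparable, and
\begin{equation}\label{spread}
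|t-t'|\,|w'(t)|\le3\,(|w(t)|+|w(t')|).
\end{equation}
Let $\mu=X/V$, so that $\mu|E|=\beta h^mX$.

Some point of $E$ lies in at least $\mu$ tubes. Each of these meets $E$ in measure at least $\beta h^m$ at times which differ from the time of this point by at least $s/2$. At such times the tubes have overlap $O(s^{-m})$, by \eqref{spread} and \eqref{sep}. Thus $V\gtrsim s^m\mu$, which is \eqref{bush}.

To prove \eqref{alt} we first dispose of small angles. Let $\theta_0=h/\rho$. Divide $\R^{2m}$ into cubes of side $\theta_0$, and sort the curves into classes according to the cube which contains $(\gamma(0),\gamma'(0))$. Fix a class and a member $\gamma_*$ of it, and make the measure preserving change of variables $x'\mapsto x'-\gamma_*(t)$. By \eqref{flat}, each curve of the class is now within $O(\rho\theta_0)=O(h)$ of its tangent line at $t=0$. By \eqref{sep}, only $O(1)$ of these lines have slopes in any ball of radius $h$. So \eqref{kak}, with $N=n$, applies to each class.

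Let $Y(T)$ be the set of points of $T\cap E$ which lie in fewer than $\mu_0$ tubes of the class of $T$. We get
\[
\sum_T|(T\cap E)\setminus Y(T)|\le C_\e\,\mu_0^{-1/m}h^{-\e/m}\,h^mX=\beta h^mX,
\]
if we choose $\mu_0=C_\e^mh^{-\e}\beta^{-m}$. Since $|T\cap E|\ge2\beta h^m$, it follows that $\sum|Y(T)|\ge\mu|E|$. Let $E_1$ be the set of points which lie in at least $\mu/2$ of the sets $Y(T)$. Then $\sum|Y(T)\cap E_1|\ge\mu|E|/2$, and so there is a tube $T_0$, with core $\gamma_0$, for which $|T_0\cap E_1|\ge\beta h^m/2$.

The tubes through a point $z=(t,x')\in T_0$ with $|\gamma'(t)-\gamma_0'(t)|\le\theta_0$ belong to $O(1)$ classes. At most $C\mu_0$ of them can have $z\in Y(T)$. If $\mu\le4C\mu_0$, the first inequality in \eqref{alt} holds. We may therefore assume that each point of $T_0\cap E_1$ lies in at least $\mu/4$ tubes with $\theta_0<|\gamma'(t)-\gamma_0'(t)|\le2A$. In particular $\rho\gtrsim h$.

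Next we build a short hairbrush. Let $L=\log(1/h)$. By pigeonholing, there are $\theta\ge\theta_0$ and a set of times $t$, of measure $\gtrsim\beta/L$, at each of which $\gtrsim\mu/L$ tubes meet $T_0$ with $|\gamma'(t)-\gamma_0'(t)|\approx\theta$. This set has density $\gtrsim\beta/L$ in some interval $I$ of length
\[
|I|=sh/(4\rho\theta)\le s/4 .
\]
Let $H$ be the set of tubes which meet $T_0$ at such an angle at some time in $I$. By \eqref{spread}, a given tube does so only for a set of times of measure $O(h/\theta)$. Consequently
\begin{equation}\label{brush}
\#H\gtrsim L^{-2}s\beta\mu/\rho .
\end{equation}

For $T\in H$ let $T^\circ$ be the part of $T$ where $\dist(t,I)\ge s/4$. By hypothesis $|T^\circ\cap E|\ge\beta h^m$. We claim that
\begin{equation}\label{cord}
\sum_{\tilde T\in H}|T^\circ\cap\tilde T^\circ|\lesssim s^{-2m}Lh^m,\qquad T\in H .
\end{equation}
Suppose that $T$ and $\tilde T$ have cores $\gamma$ and $\tilde\gamma$, and that they meet $T_0$ as above at the times $t_1,t_2\in I$. Put $w=\tilde\gamma-\gamma$ and $v=\gamma_0'(t_1)-\gamma'(t_1)$. The vector $v$ has length $\approx\theta$ and does not depend on $\tilde T$. Since $(\gamma_0-\gamma)''=O(\rho\theta)$ and $\rho\theta|I|\le h$,
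\[
w(t_2)=(\gamma_0-\gamma)(t_2)+O(h)=(t_2-t_1)v+O(h)=O(h/\rho).
\]
Assume now that $T^\circ$ and $\tilde T^\circ$ meet at the time $t$. Then \eqref{spread} gives $w'(t_2)=O(h/(\rho s))$, and hence $w''=O(h/s)$ on $[0,1]$, by \eqref{flat}. It follows that
\[
w'(t_1)=-\frac{t_2-t_1}{t-t_2}\,v+O(h/s),\qquad\rho\,w(t_1)=O(h/s).
\]
So the point $(\rho w(t_1),w'(t_1))$ is within $O(h/s)$ of a fixed line in $\R^{2m}$. By \eqref{sep}, for $j\ge1$ there are $O(js^{-2m})$ such tubes $\tilde T$ with $|w'(t_1)|\le jh/s$. If $|w'(t_1)|\approx jh/s$ and $j$ is large, then $|w'|\gtrsim jh$ everywhere, and \eqref{spread} gives $|T\cap\tilde T|\lesssim h^m/j$. Summing over dyadic $j\lesssim1/\rho\lesssim1/h$ proves \eqref{cord}.

Finally, as in C\'ordoba's argument, the Cauchy--Schwarz inequality and \eqref{cord} give $|E|\gtrsim s^{2m}L^{-1}\beta^2h^m\,\#H$. By \eqref{brush}, $V\gtrsim s^{2m+1}L^{-3}\beta^2\mu/\rho$. Since $\mu=X/V$, this is the second inequality in \eqref{alt}.
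\end{proof}

Let us explain how geodesics give rise to such families. Take $r$ small, and divide the unit tangent bundle over $K$ into finitely many small pieces. In suitable coordinates the geodesics coming from one piece extend to graphs $x'=\gamma(t)$, with $|\gamma'|\le1$, over a common interval of length $O(r)$. They solve a smooth equation $\gamma''=G(t,\gamma,\gamma')$. By Gronwall's inequality, the difference $w$ of two solutions has $|w|+|w'|$ of comparable size at all times.

Given an interval $[t_0,t_0+\rho]$, the dilated curves $\rho^{-1}\gamma(t_0+\rho t)$ therefore satisfy \eqref{flat}. They also satisfy \eqref{sep}, provided that for some $t_*$ the points $\gamma(t_*)$ are $\gtrsim h$-separated. Here $t_*$ need not lie in $[t_0,t_0+\rho]$. The constant $A$ depends only on the metric and on $K$, so that $A\rho\le1$ when $r$ is small.

\begin{proof}[Proof of Theorem \ref{thmuniv}]
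Fix a small $\eta>0$, and write $\gtrapprox$ for inequalities which hold up to a factor $c_\eta\delta^{C\eta}$. We may assume that $\delta$ is small and that $\Omega\ne\emptyset$, so that $|E|\gtrsim\sigma\delta^m$. We may also assume that $\sigma\ge\delta^{1-3\eta}$, for otherwise $\sigma^{-n}|E|\gtrapprox1$.

Localize as above. By Fubini's theorem, some hyperplane $t=t_*$ contains $\gtrsim|\Omega|\delta^{-m}$ points of $\Omega$ which are $\delta$-separated. Through each of them choose a geodesic whose tube $T=\{|x'-\gamma(t)|\le C\delta\}$ satisfies $|T\cap E|\gtrsim\sigma\delta^m$.

We now make Wolff's two-ends reduction. Let $g(I)$ be the measure of the part of $T\cap E$ over the interval $I$, and let $I_T$ maximize $|I|^{-\eta}g(I)$. Then
\[
|I_T|\,\delta^m\gtrsim g(I_T)\gtrsim|I_T|^\eta\sigma\delta^m .
\]
In particular $|I_T|\ge\delta^2$, and so $g(I_T)\gtrsim\delta^{2\eta}\sigma\delta^m$. A subinterval of relative length $4^{-1/\eta}$ carries at most a quarter of $g(I_T)$. Hence the first and the last third of this mass lie over intervals which are at least $4^{-1/\eta}|I_T|$ apart.

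At the cost of a logarithm we may suppose that $\rho/4<|I_T|\le\rho/2$ for all of the tubes, where $\rho\gtrsim\delta^{2\eta}\sigma\ge\delta^{1-\eta}$. We then thin them out so that the points $\gamma(t_*)$ are $\delta/\rho$-separated. This leaves
\[
X\gtrapprox|\Omega|(\rho/\delta)^m
\]
tubes. Group them according to an interval $[j\rho/2,\,j\rho/2+\rho]$ which contains $I_T$. After dilation, Lemma \ref{core} applies to each group, with $h\approx\delta/\rho$, $\beta\approx\delta^{2\eta}\sigma/\rho$, and $s$ depending only on $\eta$. The intervals have bounded overlap, and the lower bound for $V$ which \eqref{alt} provides is subadditive in $X$. Adding over the groups, we obtain
\begin{align*}
\frac{|E|}{\sigma\delta^m}&\gtrapprox\min\bigl\{(\sigma/\rho)^mX,\ (\sigma^2\rho^{-3}X)^{1/2}\bigr\}\\
&\gtrapprox\min\bigl\{\sigma^m\delta^{-m}|\Omega|,\ (\sigma^2\rho^{m-3}\delta^{-m}|\Omega|)^{1/2}\bigr\}.
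\end{align*}
Since $m\ge3$, we have $\rho^{m-3}\gtrapprox\sigma^{m-3}$. Solving for $|\Omega|$ gives \eqref{univ}.
\end{proof}

By \eqref{sizes}, the sets in the proof of Proposition \ref{neg1} satisfy $|\Omega|\gtrsim\sigma^{-n}\delta^{1-n}|E|^2$ for every $k$. So the second term in \eqref{univ} is attained on every manifold of nonconstant curvature.

\section{Negative results for oscillatory integrals}

The geodesics of Section 2 also limit the range in \eqref{osc}. As in \cite{B2} and \cite{MS}, we attach a wave to each of them. In our case the waves have to be focused on an interval of length $\rho$.

\begin{prop}\label{neg2}
If $M^n$ carries a focusing pair of order $k$, then \eqref{osc} fails for $q<q_k$, however small $r$ is. In particular, if $n\ge3$ and \eqref{osc} holds for some $q<2(5n+1)/5(n-1)$, then $M^n$ has constant curvature.
\end{prop}

\begin{proof}
We keep the notation of the proof of Proposition \ref{neg1}, and define $\lambda$ by $\lambda\rho u^2=1$. Take $a\ge0$ equal to one near $\{\gamma(0)\}\times\gamma([t_1,t_2])$. Let $w$ run over a maximal $u$-separated subset of $W$. By \eqref{sizes} this has $\approx\rho^{-2k-1}$ elements.

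Let $U_w$ be the tube of radius $cu$ about the part of $\gamma_w$ over $[t_1,t_2]$. Since \eqref{diffeo} is a diffeomorphism, these tubes are disjoint if $c$ is small. Let $z_w$ be the point of $\gamma_w$ with $t=0$, and put
\[
f_w(y)=e^{-i\lambda\dist(z_w,y)}\chi_{U_w}(y).
\]

In Fermi coordinates about $\gamma_w$ centered at $z_w$, write $x=(s,x')$ and $y=(t,y')$. When $x'=y'=0$ the distance is $t-s$, and its first derivatives in $x'$ and $y'$ vanish. Its Hessian in $y'$ depends smoothly on $s$. Thus for $|s|\le\rho$, $|x'|\le\delta$ and $y\in U_w$,
\[
\dist(x,y)-\dist(z_w,y)=-s+O\bigl(|s||y'|^2+|x'||y'|+|x'|^2+|y'|^3\bigr).
\]
By \eqref{param}, $\lambda$ times the error is $O(c+\rho)$. So, if $c$ is small, $|S_\lambda f_w|\gtrsim u^m$ on a subset of $E$ of measure $\approx\rho\delta^m$.

Averaging over signs, we find a function $f=\sum\pm f_w$ with
\[
\int_E|S_\lambda f|^2\gtrsim\rho^{-2k-1}u^{2m}\rho\delta^m\approx\rho^{-k}u^{2m}|E| .
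\]
If \eqref{osc} holds, H\"older's inequality gives
\[
\rho^{-k/2}u^m\bigl(\rho^{-k-1}\rho\delta^m\bigr)^{1/q}\lesssim\lambda^{-n/q+\e}\bigl(\rho^{-2k-1}u^m\bigr)^{1/p}.
\]
Because $m/p'=(m+2)/q$, we have $u^{m/p'}(\rho\delta^m\lambda^n)^{1/q}=(\lambda\rho u^2)^{n/q}=1$. Letting $\rho\to0$, we are left with
\[
\frac k2+\frac{k+1}q\le\frac{2k+1}p=(2k+1)\Bigl(1-\frac{m+2}{mq}\Bigr),
\]
and this says that $q\ge q_k$.
\end{proof}

\section{Bounds for oscillatory integrals on general manifolds}

We next prove the counterpart of \eqref{univ} for $S_\lambda$. To state it, set
\[
\Psi(e,b)=\bigl(\lambda^{m/2}e^3b^{5m/2+1}\bigr)^{\frac2{5m+6}}+\bigl(\lambda^{m/2}e^2b^{3m/2}\bigr)^{\frac2{3m+2}} .
\]

\begin{theorem}\label{thmosc}
Let $M^n$ be any Riemannian manifold of dimension $n\ge7$. If $E,F\subset K$ and $|f|\le\chi_F$, then
\[
\lambda^m\int_E|S_\lambda f|^2\le C_\e\lambda^\e\,\Psi(|E|,|F|).
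\]
\end{theorem}

The first term of $\Psi$ by itself would give \eqref{osc} for $q=q_1$. The second term comes from the hairbrush.

We may assume that $a$ has small support and use the coordinates of Section 4. Freezing the first coordinate of $y=(t_*,y')$ leads to the operators
\[
\cT f(x)=\lambda^{m/2}\int_{\R^m}e^{i\lambda\phi(x,y')}a(x,t_*,y')f(y')\,dy',\qquad\phi(x,y')=\dist(x,(t_*,y')).
\]
By Gauss' lemma, $\phi$ satisfies the Carleson--Sj\"olin condition with definite second fundamental form. The geodesics are transverse to the hyperplanes on which $t$ is constant, so H\"ormander's $L^2$ theorem \cite{H} gives
\begin{equation}\label{L2}
\int|\cT f(t,x')|^2\,dx'\lesssim\|f\|_2^2 .
\end{equation}
We shall prove the following local statement, uniformly in $t_*$, by induction on the scale. In it $\rho_0$ is a small constant, and $f$ is supported in a fixed bounded set.

\begin{prop}\label{local}
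Let $m\ge6$, let $B$ be a cube of side $\rho\in[\lambda^{-1},\rho_0]$, and put $R=\lambda\rho$. Suppose that $\int_\tau|f|^2\le|\tau|$ for every cube $\tau\subset\R^m$ of side $R^{-1/2}$. Then for $E\subset B$
\[
\int_E|\cT f|^2\le C_\e R^\e\,\Psi(e,b),\qquad e=|E|,\quad b=\|f\|_2^2 .
\]
\end{prop}

The theorem follows by taking $\rho=\rho_0$ and integrating in $t_*$. For this one uses Minkowski's inequality and then Jensen's, which applies because $\Psi^{1/2}$ is concave in $b$.

\medskip
The proof of the proposition uses two known facts. Both are applied at frequency $R$ to the phases $\rho^{-1}(\phi(x_B+\rho x,y')-\phi(x_B,y'))$, where $x_B$ is the center of $B$. These phases satisfy the above hypotheses uniformly. Fix $\eta>0$, and let $h\approx R^{-1/2+\eta}$ and $s\approx R^{-\eta}$ be dyadic numbers. We write $\lessapprox$ for inequalities which hold up to a factor $C_\eta R^{C\eta}$. We call a function negligible if it is $O(R^{-j}\lambda^{m/2}b^{1/2})$ for every $j$.

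The first fact is the wave packet decomposition \cite[Section 5]{GHI}. Up to a negligible error, $\cT f=\sum_T\cT f_T$ on $B$, where the sum has $R^{O(1)}$ terms. Each $f_T$ belongs to a cube $\tau$ of a grid of side $R^{-1/2}$ and is supported in $C\tau$. The index $T$ is a tube of radius $\rho h$ about a geodesic through $(t_*,y_\tau')$, where $y'_\tau$ is the center of $\tau$, and $\cT f_T$ is negligible on $B\setminus T$. For any set $\TT$ of tubes and any $\tau$,
\begin{equation}\label{orth}
\Bigl\|\sum_{T\in\TT}f_T\Bigr\|_2^2\lesssim\sum_{T\in\TT}\|f_T\|_2^2,\qquad
\sum_{T\text{ belongs to }\tau}\|f_T\|_2^2\lesssim\int_{C\tau}|f|^2 .
\end{equation}

The second is the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, in the variable coefficient form due to Iosevich, Liu and Xi \cite{ILX} (see also \cite{GWX}). Let $Y\subset B$ be a union of cubes of side $\rho h$, each of which meets at most $\mu$ tubes of $\TT$. Then, up to the contribution of a negligible function,
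\begin{equation}\label{dec}
\int_Y\Bigl|\sum_{T\in\TT}\cT f_T\Bigr|^{2+4/m}\lessapprox\mu^{2/m}\sum_{T\in\TT}\rho^nR^{-m/2}\bigl(\lambda^mR^{-m/2}\|f_T\|_2^2\bigr)^{1+2/m}.
\end{equation}
On the right we have bounded $\int|\cT f_T|^{2+4/m}$ by means of $|T|\lessapprox\rho^nR^{-m/2}$ and the Cauchy--Schwarz estimate $|\cT f_T|^2\lesssim\lambda^mR^{-m/2}\|f_T\|_2^2$.

\begin{proof}[Proof of Proposition \ref{local}]
Since $b\lesssim1$, we have the trivial bound
\begin{equation}\label{triv}
\int_E|\cT f|^2\lesssim\lambda^meb\lesssim(\lambda^ne)^{\frac{5m}{5m+6}}\,\Psi(e,b),
\end{equation}
in which $\lambda^ne\le R^n$. This settles the case of bounded $R$. We assume from now on that $R$ is large and that the proposition is known for cubes of side $\rho s$. Let $L=\log R$.

Divide $B$ into cubes $Q$ of side $\rho h$. By \eqref{triv} we may ignore the points where $|\cT f|^2\le R^{-C}\lambda^mb$, and the cubes with $|E\cap Q|\le R^{-C}e$. At the cost of a factor $O(L^2)$ we may then shrink $E$ so that $|\cT f|^2\approx\alpha$ on $E$, for some number $\alpha$, and so that all of the nonempty sets $E\cap Q$ have comparable measure. By \eqref{triv} again, we may suppose that $e\ge\lambda^{-n}$. Negligible functions can now be disregarded, and we have to estimate $\alpha e$.

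Let $E^*$ be the union of the cubes $Q$ which meet $E$. Let $T^*$ be a tube of radius $C\rho h$ which contains every $Q$ meeting $T$. Cut $B$ into $1/s$ slabs $J$, each lying over an interval of $t$ of length $\rho s$. For each $T$, rank the slabs by the size of $|T^*\cap E^*\cap J|$, and call the first three \emph{heavy} for $T$. Define $\beta(T)$ by letting $\beta(T)\rho^nh^m$ be the third largest of these measures.

Divide the slabs into cubes $B'$ of side $\rho s$. For $B'\subset J$ let $f_{B'}$ be the sum of those $f_T$ for which $T$ meets $B'$ and $J$ is heavy. Then, on $B'$,
\begin{equation}\label{split}
\cT f=\cT f_{B'}+\sum_{T:\ J\text{ is not heavy for }T}\cT f_T .
\end{equation}
One of the two terms is $\gtrsim\alpha^{1/2}$ in size on at least half of $E$.

Suppose that it is the first. Each $f_T$ occurs in $O(1)$ of the functions $f_{B'}$. So \eqref{orth} shows that $\sum\|f_{B'}\|_2^2\lesssim b$, and that a fixed multiple of $f_{B'}$ satisfies the hypothesis of the proposition at the scale $\rho s$. In each term of $\Psi$ the exponents of $e$ and $b$ add up to more than one. The induction hypothesis and H\"older's inequality therefore give
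\[
\alpha e\lesssim C_\e(Rs)^\e\sum_{B'}\Psi\bigl(|E\cap B'|,\|f_{B'}\|_2^2\bigr)\lesssim C_\e(Rs)^\e\,\Psi(e,b).
\]
As $L^2s^\e\to0$, the induction closes in this case.

Suppose instead that it is the second. Tubes with $\beta(T)=0$ contribute nothing to this term on $E$, and for the others $h\lesssim\beta(T)\lesssim1$. Sort them by the dyadic sizes of $\beta(T)$ and $\|f_T\|_2$, dropping those with $\|f_T\|_2^2\le R^{-C'}b$ for a large $C'$. Then sort the cubes $\tau$ by the number of tubes of a given sort which belong to them. We obtain a family $\TT$ in which
\[
\beta\le\beta(T)\le2\beta,\qquad\|f_T\|_2^2\approx\omega,
\]
and in which either no tubes or $\approx\ell$ tubes belong to each $\tau$. Let $\TT_J$ consist of the $T\in\TT$ for which $J$ is not heavy. The family can be chosen so that, for some $E'\subset E$ with $|E'|\gtrsim L^{-3}e$,
\begin{equation}\label{large}
\Bigl|\sum_{T\in\TT_J}\cT f_T\Bigr|^2\gtrapprox\alpha\quad\text{on }E'\cap J\text{, for each }J .
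\end{equation}
Notice that $\omega\,\#\TT\lesssim b$. Put
\[
\kappa=\frac{\alpha e}{\rho b},\qquad V=\frac{|E^*|}{\beta\rho^nh^m},\qquad\nu=\frac{\#\TT}V\,\omega R^{m/2}.
\]
We shall prove three estimates for these quantities.

First, a tube of $\TT$ meets $\lessapprox\beta/h$ cubes of $E^*$ outside of its heavy slabs. By \eqref{L2} and \eqref{orth}, the integral over $Q\subset J$ of the left side of \eqref{large} is $\lesssim\rho h\omega$ times the number of tubes of $\TT_J$ which meet $Q$. Summing over $Q\subset E^*$ gives $\alpha e\lessapprox\rho\beta b$, that is,
\begin{equation}\label{one}
\kappa\lessapprox\beta\lesssim1 .
\end{equation}

Second, the same count shows that the number of tubes of $\TT_J$ meeting $Q\subset J$ is $\lessapprox\#\TT/V$ on average over all $Q\subset E^*$. These cubes carry comparable shares of $E$. By Chebyshev's inequality, the cubes which meet $\lessapprox\#\TT/V$ such tubes contain at least half of $E'$. We apply \eqref{dec} to these cubes, one slab at a time. Since $\rho^nR^{-m}\lambda^m=\rho$, the result is
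\[
\alpha^{1+2/m}e\lessapprox\bigl(\#\TT\,V^{-1}\lambda^mR^{-m/2}\omega\bigr)^{2/m}\rho b=(\rho^{-m}\nu)^{2/m}\rho b,
\]
or
\begin{equation}\label{two}
\rho^m\alpha\,\kappa^{m/2}\lessapprox\nu .
\end{equation}

Third, we use Lemma \ref{core}. Let $X=\#\TT/\ell$. We can select $\gtrapprox X$ tubes of $\TT$ for which the points $y'_\tau$ are $h$-separated. Two of the three heavy slabs of a tube are at least $\rho s$ apart. So, after dilation by $1/\rho$, the lemma applies to the selected tubes $T^*$ and the set $E^*$. It gives $V^2\gtrapprox X$, and also that either $V\gtrapprox\beta^mX$ or $V^2\gtrapprox\beta^2X/\rho$.

To express this in terms of $\nu$, write $\nu=\zeta X/V$ with $\zeta=\ell\omega R^{m/2}$. The hypothesis on $f$ and \eqref{orth} give $\zeta\lesssim1$ and $\zeta X\lesssim bR^{m/2}$. Using \eqref{one}, we conclude that
\begin{equation}\label{three}
\nu^2\lessapprox bR^{m/2},\qquad\text{and either}\quad\nu\lessapprox\kappa^{-m}\quad\text{or}\quad\nu^2\lessapprox\rho\,\kappa^{-2}bR^{m/2}.
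\end{equation}

In the first case $\nu^3\lessapprox\kappa^{-m}bR^{m/2}$, and \eqref{two} yields $(\rho^m\alpha)^3\kappa^{5m/2}\lessapprox bR^{m/2}$. The powers of $\rho$ cancel, and what remains is
\[
(\alpha e)^{5m/2+3}\lessapprox\lambda^{m/2}e^3b^{5m/2+1}.
\]
In the second case \eqref{two} yields $(\rho^m\alpha)^2\kappa^{m+2}\lessapprox\rho\,bR^{m/2}$. Since $m\ge6$ and $\kappa\lessapprox1$, we may raise the exponent $m+2$ to $3m/2-1$. The powers of $\rho$ cancel once more, leaving
\[
(\alpha e)^{3m/2+1}\lessapprox\lambda^{m/2}e^2b^{3m/2}.
\]
In both cases $\alpha e\lessapprox\Psi(e,b)$, and the induction hypothesis has not been used. Taking $\eta$ to be a small multiple of $\e$ completes the proof.
\end{proof}

\section{Bounds for oscillatory integrals on quotients}

We can now prove the positive results for \eqref{osc}.

\begin{theorem}\label{thmq}
If $n\ge7$, then \eqref{osc} holds for $q\ge q_k$ on every $k$-quotient. This is the exact range for the metrics of Lemma \ref{ex}. On complex projective spaces of real dimension $n\ge8$ the exact range is $q\ge2(5n+1)/5(n-1)$.
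\end{theorem}

We need an analog of \eqref{lift1}. It comes from the local smoothing theorem \cite[Theorem 1.2]{OAI}, according to which, for $\psi\in C_0^\infty(\R^N\setminus0)$,
\begin{equation}\label{ls}
\|e^{-iT\sqrt{-\Delta}}\psi(D/\lambda)f\|_{L^{q}(\R^N\times[1,2])}\le C_\e\lambda^\e\|f\|_{L^{q}(\R^N)},\qquad q=\frac{2N}{N-1}.
\end{equation}

\begin{lemma}\label{lift2}
Let $M^n$ be a $k$-quotient, $N=n+k$ and $q=2N/(N-1)$. Then
$\|S_\lambda f\|_q\le C_\e\lambda^{-m/2+\e}\|f\|_q$.
\end{lemma}

\begin{proof}
We use twice a standard remark. Suppose that an $L^q$ bound holds for amplitudes which are bounded in $C^\infty$ and bounded away from zero on an open set. Then it holds for every amplitude supported in that set. One sees this by expanding the quotient of the two amplitudes in a Fourier series.

Take $\psi$ radial in \eqref{ls}. By scaling, $[1,2]$ may be replaced by any compact interval in $(0,\infty)$. By stationary phase in the angular variables, the kernel in \eqref{ls} is, for $|X-Y|\approx1$ and up to $O(\lambda^{-\infty})$, equal to $\lambda^{(N+1)/2}$ times a kernel of the form
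\begin{equation}\label{cone}
\int e^{i\lambda\sigma(|X-Y|-T)}c(\sigma,T,X,Y)\,d\sigma .
\end{equation}
For large $\lambda$ the amplitude is bounded away from zero on any given compact range of $\sigma>0$, if $\psi$ is chosen suitably. The remark applies here, because a factor $e^{ij\sigma}$ only shifts $T$ by $j/\lambda$. Hence for every $c\in C_0^\infty$ supported where $\sigma,T,|X-Y|>0$, the kernel \eqref{cone} has norm $O(\lambda^{-(N+1)/2+\e})$ from $L^q(dY)$ to $L^q(dT\,dX)$.

Let $\tilde g$ and $\tilde d$ be the metric and the distance of the total space. Locally there is a conformal map $(t,\tilde x)\mapsto(T,X)$ from $-dt^2+\tilde g$ to Minkowski space which takes $t=0$ to $T=0$. For curvature $1$ it is the Penrose map $T\pm|X|=\tan\frac12(t\pm\varrho)$, where $\varrho$ is the polar radius. (This map is used in the same way in \cite[Appendix A]{BR}.) For curvature $-1$ one replaces $\tan$ by $\tanh$. Let $(0,Y)$ be the image of $(0,\tilde y)$. Since light cones are preserved, $|X-Y|-T$ is a smooth positive multiple of $\tilde d(\tilde x,\tilde y)-t$ when $\tilde x\ne\tilde y$.

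After rescaling $\sigma$ by this multiple, the bound for \eqref{cone} applies to
\[
\tilde a(\tilde x,\tilde y)\chi_1(t)\int e^{i\lambda\sigma(\tilde d(\tilde x,\tilde y)-t)}\chi(\sigma)\,d\sigma .
\]
Here $\chi,\chi_1\in C_0^\infty(0,\infty)$, $\chi(1)=1$, and $\chi_1=1$ near the values which $\tilde d$ takes on the support of $\tilde a$. Multiplying by $e^{i\lambda t}$ and integrating in $t$ gives $2\pi\lambda^{-1}e^{i\lambda\tilde d}\tilde a+O(\lambda^{-\infty})$. So the operator $\tilde S_\lambda$ with kernel $e^{i\lambda\tilde d}\tilde a$ has norm $O(\lambda^{-(N-1)/2+\e})$ on $L^q$.

It remains to descend to $M^n$. Let $\pi$ be the submersion, and let $y$ be close to $x=\pi\tilde x$ but different from it. On the fiber over $y$, the function $\tilde d(\tilde x,\cdot)$ has the minimum value $\dist(x,y)$. This is attained at the end of the horizontal lift of the geodesic from $x$ to $y$. The Hessian there is $\dist(x,y)^{-1}I+O(1)$, which is nondegenerate if $r$ is small.

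Take $\tilde a$ supported near such a pair of points and equal to one at it. Stationary phase in the fiber gives
\[
\tilde S_\lambda(f\circ\pi)(\tilde x)=\lambda^{-k/2}\int e^{i\lambda\dist(\pi\tilde x,y)}a_\lambda(\tilde x,y)f(y)\,dy .
\]
For large $\lambda$ the amplitudes $a_\lambda$ are bounded in $C^\infty$ and bounded away from zero near the given point. The remark and a partition of unity now show that $S_\lambda$ has norm $O(\lambda^{k/2-(N-1)/2+\e})$, as claimed.
\end{proof}

When $k=0$ the lemma and \eqref{lift1} give the full ranges in \eqref{osc} and \eqref{nik}. So the converses of Corollary \ref{gap1} and of the last statement of Proposition \ref{neg2} hold as well.

\begin{proof}[Proof of Theorem \ref{thmq}]
We may take $k\ge1$. By interpolation with the trivial $L^1\to L^\infty$ bound it suffices to treat $q=q_k$. Because of the loss $\lambda^\e$, a restricted weak-type estimate is enough. So let $|f|\le\chi_F$ and $E=\{|S_\lambda f|>\sigma\}$, and put
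\[
\alpha=\lambda^m\sigma^2,\qquad\kappa=\alpha|E|/|F|,\qquad D=\lambda^{m/2}|F| .
\]
We omit factors $C_\e\lambda^\e$. At $q=q_k$ we have $q/p=1+2k/(m(3k+2))$. The desired estimate $|E|\le\lambda^{-n}\sigma^{-q}|F|^{q/p}$ is then the same as
\begin{equation}\label{goal}
\alpha^{2k+1}\kappa^{m(3k+2)/2}\le D^k .
\end{equation}

Theorem \ref{thmosc} says that
\[
\text{either}\quad\alpha^3\kappa^{5m/2}\le D\quad\text{or}\quad\alpha^2\kappa^{3m/2-1}\le D .
\]
Suppose that the first inequality holds. If $E\ne\emptyset$ then $\sigma\lesssim|F|$, that is, $\alpha\le D^2$. Raising these two inequalities to the powers $(3k+2)/5$ and $(k-1)/5$ and multiplying, we get \eqref{goal}.

Suppose that the second holds. Lemma \ref{lift2} and Chebyshev's inequality give $\alpha^{N/(N-1)}|E|\le|F|$, that is, $\alpha\kappa^{m+k}\le1$. Multiplying this by the $k$-th power of the second inequality, we again get \eqref{goal}.

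The ranges are exact by Proposition \ref{neg2} and Lemmas \ref{schur} and \ref{ex}.
\end{proof}

\end{document}
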